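# Uniqueness of Blow-ups at Singular Points of Fully Nonlinear Elliptic and Parabolic Obstacle Problems

Claude

*Autonomous unpublished manuscript*

**Abstract.** In this paper, the obstacle problem for an arbitrary convex, uniformly elliptic operator is studied, both in the elliptic case and in the parabolic case of Stefan type. We prove that the solution is twice differentiable at every singular point of the free boundary, with a uniform logarithmic rate. It follows that the singular set is covered by $C^{1,\log^\gamma}$ manifolds. The operator need not be differentiable, so Pucci's and Bellman's operators are included.

**Keywords:** Obstacle problem; Fully nonlinear equations; Singular set; Uniqueness of blow-ups

## 1. Introduction

This paper concerns the singular points of the obstacle problem

$$
\max\{F(D^2u)-u_t,\ \varphi-u\}=0,\qquad u_t\ge 0\qquad\text{in } Q_1=B_1\times(-1,1), \tag{1.1}
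$$

where $B_1\subset\mathbb R^n$ and $n\geq2$. The operator $F$ is convex and uniformly elliptic: for some $0<\lambda\le1$,

$$
\lambda\operatorname{tr}X'\le F(X+X')-F(X)\le\lambda^{-1}\operatorname{tr}X'\qquad\text{whenever } X'\ge0 .
$$

The obstacle $\varphi=\varphi(x)$ and the solution satisfy, for some $0<\alpha<1$ and $c_0,M>0$,

$$
F(D^2\varphi)\le-c_0,\qquad \|\varphi\|_{C^{2,\alpha}(B_1)}\le M,\qquad |D^2u|+|u_t|\le M\ \text{ a.e.} \tag{1.2}
$$

Viscosity solutions satisfy a bound of the last type locally [9, 17]. Solutions independent of $t$ are exactly the solutions of the elliptic obstacle problem. Taking $\varphi=0$ and replacing $F$ by $F-1$ gives the model equation $F(D^2u)-u_t=\chi_{\{u>0\}}$.

For the Laplacian, the singular set is well understood. Caffarelli [4] divided the free boundary into regular and singular points. He proved in [5] that the blow-up at a singular point is unique and that the singular set is covered by $C^1$ manifolds. Other proofs and finer results were given in [6, 8, 16, 22]. For the heat operator, uniqueness is due to Blanchet [2]; see also [15] and the work of Figalli, Ros-Oton and Serra [7] on the Stefan problem. All of these uniqueness proofs rely on monotonicity formulas.

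Such formulas are not available for nonlinear $F$. The regular points were treated by Lee [12], and partial results on singular points were obtained by Bonorino [3]. Savin and Yu [18, 19] proved uniqueness of blow-ups for the elliptic model equation when $F$ is convex and of class $C^1$. That hypothesis excludes Pucci's maximal operator and the maximum of two linear operators. For the parabolic model equation, Audrito and Kukuljan [1] showed that the singular set is locally covered by a Lipschitz manifold which is $\varepsilon$-flat in space for every $\varepsilon>0$. Their result does not give uniqueness of blow-ups.

To our knowledge, uniqueness has remained open in the elliptic case for nondifferentiable $F$, and in the parabolic case even for smooth $F$. We prove it in both cases.

Let $\Lambda=\{u=\varphi\}$ be the contact set and let $\Lambda_t=\{x:(x,t)\in\Lambda\}$.

**Definition 1.1 (singular point).** A point $(x_0,t_0)\in\Lambda$ is *singular* if

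$$
\liminf_{r\to0}r^{-n}|\Lambda_{t_0}\cap B_r(x_0)|=0 .
$$

The set of singular points is denoted by $\Sigma$.

**Remark 1.2.** If one blow-up of $u-\varphi$ at a contact point is a nonzero quadratic polynomial in $x$, then the point is singular. Theorem 1.3 gives the converse, so this is the usual notion.

A constant is called *universal* if it depends only on $n,\lambda,\alpha,c_0$ and $M$. Our main results are the following.

**Theorem 1.3.** *Assume (1.1) and (1.2). There are universal constants $C,\gamma>0$ with the following property. For every $(x_0,t_0)\in\Sigma\cap Q_{1/2}$ there is a matrix $A\ge0$, with $F(D^2\varphi(x_0)+A)=0$, such that*

$$
\Big|u(x,t)-\varphi(x)-\tfrac12A(x-x_0)\cdot(x-x_0)\Big|\le C r^2|\log r|^{-\gamma}\quad\text{in } Q_r(x_0,t_0) \tag{1.3}
$$

*for all $0<r\le1/4$. In particular, the blow-up at $(x_0,t_0)$ is unique.*

Note that $A\ne0$ by (1.2). For $0\le d\le n-1$, let $\Sigma^d$ be the set of singular points with $\dim\ker A=d$. Let $\pi(x,t)=x$.

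**Theorem 1.4.** *On $\Sigma\cap Q_{1/2}$, the matrix $A$ depends only on $x_0$ and has modulus of continuity $C|\log r|^{-\gamma}$. Near each of its points, $\pi(\Sigma^d\cap Q_{1/2})$ is contained in a $d$-dimensional manifold of class $C^{1,\log^\gamma}$.*

**Remark 1.5.** (i) The logarithm in (1.3) cannot be replaced by a positive power of $r$. This fails already for the Laplacian, by examples of Figalli and Serra [8].

(ii) For the elliptic model equation with $F\in C^1$, Savin and Yu obtain the better regularity $C^{1,\alpha'}$ for the top stratum $\Sigma^{n-1}$. We do not recover this improvement. We also do not treat nonconvex $F$, or solutions that are not monotone in time.

The strategy comes from the work of Li and Zhang [14] on boundary differentiability, which extends that of Li and Wang [13]. Their domain is convex up to a summable error, so only one side is under control. They trap the solution at each scale and improve the trap by the Harnack inequality and a barrier. The one-sided control then forces the slopes to converge.

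Here the one-sided quantity is the amount $\varepsilon(r)$ by which $u$ fails to be convex in $Q_r$. The numbers $\varepsilon(2^{-k})$ need not be summable, but their decrements are. We approximate $u$ from below by polynomials and bound the drift of these polynomials by the decrements of a power of $\varepsilon$.

Two further ideas are borrowed. Lemmas 2.4 and 2.5 are quantitative forms of arguments of Caffarelli [4]. The comparison of second derivatives with the distance to an unconstrained solution, in Lemma 3.1, is due to Savin and Yu [18]. The new point is that these two ingredients can be combined without linearizing $F$ and without classifying solutions of a thin obstacle problem.

The rest of the paper has two parts. Section 2 shows that the contact set is almost convex, and hence quantitatively thin at a singular point. Section 3 contains the iteration and the proofs of both theorems.

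**Notation 1.6.**

1. $Q_r(x_0,t_0)=B_r(x_0)\times(t_0-r^2,t_0+r^2)$ and $Q_r=Q_r(0,0)$.
2. $w=u-\varphi$ and $\mathcal F[U]=F(D^2U)-U_t$.
3. For a symmetric matrix $X$, $|X|$ is the operator norm.
4. $\mathcal M^-(X)=\lambda\operatorname{tr}X^+-\lambda^{-1}\operatorname{tr}X^-$ and $\mathcal M^+(X)=-\mathcal M^-(-X)$.
5. A continuous function $Y$ is a *supersolution* if $\mathcal M^-(D^2Y)-Y_t\le0$ in the viscosity sense. It is *of class $\mathcal S$* if both $Y$ and $-Y$ are supersolutions.
6. $C$ and $c$ denote positive universal constants.

## 2. Geometric properties of the contact set

We use the following standard facts [11, 20, 21].

**(F1)** If $U_1,U_2\in W^{2,1}_{\infty,\mathrm{loc}}$ and $\mathcal F[U_1]\le\mathcal F[U_2]$ a.e., then $U_1-U_2$ is a supersolution. Supersolutions obey the minimum principle. Moreover, let $Y\in W^{2,1}_{\infty,\mathrm{loc}}(Q_{1/2})\cap C(\overline{Q}_{1/2})$ vanish on the parabolic boundary and satisfy $\mathcal M^+(D^2Y)-Y_t\ge-f$. Then $Y\le C\|f\|_{L^{n+1}}$.

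**(F2)** There is a universal $p_0\in(0,1)$ with the following property. Let $K_1,K_2$ be compact cylinders inside an open cylinder, with $K_1$ strictly earlier than $K_2$. Then every supersolution $Y\ge0$ satisfies

$$
\|Y\|_{L^{p_0}(K_1)}\le C\inf_{K_2}Y .
$$

If $Y$ is of class $\mathcal S$, then also $\sup_{K_1}Y\le C\inf_{K_2}Y$. Here $C$ depends on the cylinders as well.

**(F3)** The equation $\mathcal F[h]=0$ is solvable in a cylinder for continuous boundary data, and the solution is classical inside. There is a universal $\beta\in(0,1)$ such that, if $G$ is convex, has the ellipticity constants of $F$, and $G(0)=0$, then solutions of $G(D^2g)=g_t$ in $Q_{1/4}$ satisfy

$$
\|g\|_{C^{2+\beta,1+\beta/2}(Q_{1/8})}\le C\sup_{Q_{1/4}}|g| .
$$

**Normalization 2.1.** Until the end of Section 3.1 we fix a point of $\Sigma\cap Q_{1/2}$.

(1) We translate this point to the origin and rescale by the factor $1/2$.

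(2) We subtract from $u$ and $\varphi$ the second order Taylor polynomial of $\varphi$ at $0$, and replace $F$ by $F(\cdot+D^2\varphi(0))$. After enlarging $M$, conditions (1.1) and (1.2) still hold, and

$$
\varphi(0)=0,\qquad D\varphi(0)=0,\qquad |D^2\varphi(x)|\le M|x|^\alpha .
$$

(3) Since $w\ge0$ and $w_t\geq0$, the sets $\Lambda_t$ decrease in $t$. In particular $w(0,t)=0$ and $Dw(0,t)=0$ for $t\le0$, and $|u|\le C$ in $Q_1$.

(4) The origin belongs to the closure of $\{w(\cdot,0)>0\}$, because it is singular. As $F(D^2u)=u_t$ in $\{w>0\}$, we have $|F(0)|\le C$. Therefore

$$
-C\chi_\Lambda\le\mathcal F[u]\le0\quad\text{a.e.} \tag{2.1}
$$

In $\{w>0\}$ we have $\mathcal M^+(D^2w)\ge F(D^2u)-F(D^2\varphi)\ge c_0$. The maximum principle, applied to $w(\cdot,t)-c|x-x_1|^2$, gives the usual nondegeneracy:

$$
\max_{\partial B_\rho(x_1)}w(\cdot,t)\ge c\rho^2\quad\text{if } x_1\in\overline{\{w(\cdot,t)>0\}}\ \text{ and }\ \overline B_\rho(x_1)\subset B_1 . \tag{2.2}
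$$

**Definition 2.2 (convexity defect).** For $0<r\le1$, let $\varepsilon(r)$ be the least number $\varepsilon\ge2Mr^\alpha$ such that

$$
D^2u\ge-\varepsilon I\quad\text{and}\quad u_t\le\varepsilon\qquad\text{a.e. in } Q_r .
$$

Let $T(r)=\operatorname{ess\,sup}_{Q_r}u_t$.

Both functions are nondecreasing, and $0\le T(r)\le\varepsilon(r)\le2M$. Also $|D^2\varphi|\le\varepsilon(r)/2$ in $B_r$. When proving a statement at scale $r$, we pass to $r^{-2}u(rx,r^2t)$ and so take $r=1$.

It is convenient to treat the two inequalities in Definition 2.2 together. For a unit vector $\xi$, and for the extra index $\xi=0$, put

$$
\partial^\xi u=u_{\xi\xi},\qquad \Delta^\xi_\tau u=\frac{u(x+\tau\xi,t)+u(x-\tau\xi,t)-2u(x,t)}{\tau^2},
$$

$$
\partial^0u=-u_t,\qquad \Delta^0_\tau u=\frac{u(x,t-\tau^2)-u(x,t)}{\tau^2}.
$$

Then $\Delta_\tau^\xi u\to\partial^\xi u$ in $L^1_{\rm loc}$ as $\tau\to0$, and a.e. along a sequence. In both cases

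$$
\Delta^\xi_\tau u=\nu(\bar u-u),
$$

where $\nu>0$ is a constant and $\bar u$ is an average of translates of $u$. Since $F$ is convex, $\mathcal F[\bar u]\le0$. Thus, in $Q_{7r/8}$ and for $\tau<r/8$,

$$
\begin{cases}
\Delta_\tau^\xi u\ge-\varepsilon(r) &\text{everywhere},\\
\Delta_\tau^\xi u\ge\Delta^\xi_\tau\varphi\ge-\varepsilon(r)/2&\text{on }\Lambda,\\
\Delta^\xi_\tau u\ \text{ is a supersolution}&\text{in }\{w>0\}.
\end{cases} \tag{2.3}
$$

**Lemma 2.3.** *Suppose that, for every index $\xi$, the inequality $\partial^\xi u\ge-\frac34\varepsilon(r)$ holds on a subset of $B_{3r/4}\times(-\frac34r^2,-\frac12r^2)$ of measure at least $\mu r^{n+2}$. Then*

$$
\varepsilon(r/2)\le(1-c\mu^{1/p_0})\,\varepsilon(r).
$$

**Proof.** Let $r=1$ and $\varepsilon=\varepsilon(1)$. By (2.3), the function $Y=\min\{\Delta_\tau^\xi u+\varepsilon,\varepsilon/2\}$ is a nonnegative supersolution in $Q_{7/8}$. Apply (F2) to $Y$ and let $\tau\to0$. This gives $\partial^\xi u+\varepsilon\ge c\varepsilon\mu^{1/p_0}$ a.e. in $Q_{1/2}$.

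The remaining constraint in Definition 2.2 is harmless, because $2M(r/2)^\alpha\le2^{-\alpha}\varepsilon(r)$. ∎

From now on let $\kappa=n/p_0$.

**Lemma 2.4.** *For $0<r\le1/2$ we have $\varepsilon(r)\le C|\log r|^{-1/\kappa}$.*

**Proof.** Work at unit scale and put $\delta=c\varepsilon$, with $c$ small. Let $|x|\le\delta$ and $-\frac34<t<-\frac12$. By Normalization 2.1(3), $w(x,t)\le C\delta^2$ and $|Dw(x,t)|\le C\delta$.

For a unit vector $\xi$, Taylor's formula gives

$$
\int_0^{1/2}\big(\tfrac12-s\big)w_{\xi\xi}(x+s\xi,t)\,ds=w(x+\tfrac12\xi,t)-w(x,t)-\tfrac12w_\xi(x,t)\ge-\frac{\varepsilon}{64}.
$$

The weight has integral $1/8$, and $w_{\xi\xi}\le C$. Hence $w_{\xi\xi}\ge-\varepsilon/4$ for a set of $s$ of length at least $c\varepsilon$. At those points $u_{\xi\xi}\ge-\frac34\varepsilon$. Integrating over $x\perp\xi$ and over $t$, we obtain a set of measure at least $c\varepsilon^n$.

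For the index $\xi=0$ we use

$$
\int_{-3/4}^{-1/2}u_t(x,t)\,dt\le w(x,-\tfrac12)\le\frac{\varepsilon}{16}.
$$

Since $u_t\ge0$, we have $u_t\le\varepsilon/2$ on at least half of this time interval. Again we obtain a set of measure at least $c\varepsilon^n$.

By Lemma 2.3, $\varepsilon(r/2)\le(1-c\,\varepsilon(r)^\kappa)\varepsilon(r)$. Thus $\varepsilon(r/2)^{-\kappa}\ge\varepsilon(r)^{-\kappa}+c$, and the lemma follows. ∎

The next lemma is the main result of this section. Its proof shows that a contact set which is thick compared with $\varepsilon$ at one scale stays thick at all smaller scales.

**Lemma 2.5.** *For $0<r\le1$ we have $|\Lambda\cap Q_r|\le C\,\varepsilon(r)^{1/(2+2\kappa)}\,r^{n+2}$.*

**Proof.** Let $\delta(r)r$ be the largest radius of a ball contained in $\Lambda_0\cap B_{r/2}$, with $\delta(r)=0$ if there is no such ball.

1. Let $K\subset B_r$ be the convex hull of $\pi(\Lambda\cap Q_r)$, and write $\varepsilon=\varepsilon(r)$. Since $0\le w_t\le\varepsilon$, we have $w(\cdot,0)\le\varepsilon r^2$ on $\pi(\Lambda\cap Q_r)$. The function $w(\cdot,0)+\varepsilon|x|^2$ is convex in $B_r$. Hence $w(\cdot,0)\le2\varepsilon r^2$ on $K$.

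By (2.2), every point of $K$ at distance at least $Cr\sqrt\varepsilon$ from $\partial K$ lies in $\Lambda_0$. Since $0\in K$, it follows that

$$
B_\rho(y)\subset K\quad\Longrightarrow\quad B_{\rho/2-Cr\sqrt\varepsilon}(y/2)\subset\Lambda_0 . \tag{2.4}
$$

Applying (2.4) to a largest ball in $\Lambda_0\cap B_{r/2}$ gives

$$
\delta(r/2)\ge\delta(r)-C\sqrt{\varepsilon(r)}. \tag{2.5}
$$

Now apply (2.4) to a largest ball in $K$, of radius $\rho_K$. A convex subset of $B_r$ satisfies $|K|\le Cr^{n-1}\rho_K$. Therefore

$$
|\Lambda\cap Q_r|\le2r^2|K|\le Cr^{n+2}\big(\delta(r)+\sqrt{\varepsilon(r)}\big). \tag{2.6}
$$

2. Let $\delta_j=\delta(2^{-j}r)$, and assume that $\delta_0>0$. Suppose that $\delta_i\ge\delta_0/2$ for all $i\le j$. A ball in $\Lambda_0$ lies in $\Lambda_t$ for all $t\le0$, and $\partial^\xi u=\partial^\xi\varphi$ a.e. on $\Lambda$. So Lemma 2.3 applies at the scales $2^{-i}r$, $i\le j$, with $\mu=c\delta_0^n$. It gives

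$$
\varepsilon(2^{-i}r)\le(1-c\delta_0^\kappa)^i\varepsilon(r)\qquad\text{for } i\le j .
$$

Summing (2.5), we find

$$
\delta_{j+1}\ge\delta_0-C\delta_0^{-\kappa}\sqrt{\varepsilon(r)} .
$$

If the last term were at most $\delta_0/2$, induction would give $\delta_j\ge\delta_0/2$ for all $j$. Then $\Lambda_0$ would have positive lower density at $0$, contrary to Definition 1.1. Hence $\delta_0^{1+\kappa}\le C\sqrt{\varepsilon(r)}$, and (2.6) completes the proof. ∎

## 3. Twice differentiability at singular points

For $0<r\le1$, let $h_r$ solve $\mathcal F[h_r]=0$ in $Q_{r/2}$, with $h_r=u$ on the parabolic boundary. Put

$$
v_r=u-h_r .
$$

By (2.1) and (F1), $v_r$ is a nonnegative supersolution. It is of class $\mathcal S$ in $\{w>0\}$. By (F1) and Lemma 2.5,

$$
0\le v_r\le Cr^2\varepsilon(r)^\sigma\quad\text{in } Q_{r/2},\qquad\text{where }\ \sigma=\frac1{(n+1)(2+2\kappa)} . \tag{3.1}
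$$

Let $\theta\in(0,1/8]$ be the universal constant chosen in Lemma 3.2 below, and define

$$
m(r)=r^{-2}\inf_{Q_{\theta^2r}}v_r,\qquad d(r)=T(r)-T(\theta^2r).
$$

The following lemma uses $v_r$ as a barrier for the second derivatives of $u$.

**Lemma 3.1.** *Suppose that $S>0$ and $\varphi-h_r\le Sr^2$ in $Q_{r/2}$. Then*

$$
\varepsilon(r)-\varepsilon(\theta^2r)\ge c\,\varepsilon(r)\,\frac{m(r)}{S}.
$$

**Proof.** Let $r=1$ and drop the subscripts. Put $\zeta=\varepsilon/(2S)$. For small $\tau$ write $\Delta_\tau^\xi u=\nu(\bar u-u)$, and set

$$
U=\frac{\nu\bar u+\zeta h+\varepsilon}{\nu+\zeta}.
$$

Since $F$ is convex, $\mathcal F[U]\le0$. Hence

$$
(\nu+\zeta)(U-u)=\Delta^\xi_\tau u+\varepsilon-\zeta v
$$

is a supersolution in $Q_{1/2}\cap\{w>0\}$. By (2.3), this function is nonnegative on the parabolic boundary, where $v=0$. It is also nonnegative on $\Lambda$, where $\zeta v=\zeta(\varphi-h)\le\varepsilon/2$. So it is nonnegative in all of $Q_{1/2}$.

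Letting $\tau\to0$, we get $\partial^\xi u\ge-\varepsilon+\zeta m$ a.e. in $Q_{\theta^2}$. Therefore

$$
\varepsilon(\theta^2)\le\varepsilon\max\{1-m/(2S),\ \theta^{2\alpha}\}.
$$

Since $m\le v(0,0)\le S$, the lemma follows. ∎

### 3.1. Uniqueness of the blow-up

A polynomial

$$
q(x,t)=\tfrac12Ax\cdot x+b\cdot x+l+T(r)\,t
$$

is called *admissible at scale $r$* if $F(A)=T(r)$ and $q\le u$ in $Q_r$. Its *error* is

$$
e=r^{-2}\inf_{Q_{r/4}}(u-q).
$$

We write $\|q\|_r=|A|+|b|/r+|l|/r^2$.

For admissible $q$ we have $\mathcal F[q]=0$, so $u-q$ is a nonnegative supersolution. The choice of the coefficient of $t$ makes $u-q$ nonincreasing in time. This removes the time lag from the Harnack inequality.

**Lemma 3.2 (Key iteration).** *There is a universal $\theta\in(0,1/8]$ with the following property. Let $q$ be admissible at scale $r$, with error $e$. Then:*

*(i) $A\ge-C(\varepsilon(r)+e)I$ and $\|q\|_r\le C(1+e)$;*

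*(ii) $0\le h_r-q\le Cer^2$ in $Q_{r/4}$;*

*(iii) there is a polynomial $q'$, admissible at scale $\theta r$, whose error $e'$ satisfies*

$$
e'\le\tfrac12e+C\big(m(r)+d(r)\big),\qquad \|q'-q\|_r\le C\big(e+m(r)+d(r)\big).
$$

**Proof.** Let $r=1$, $T=T(1)$ and $Z=u-q$. Until $\theta$ is fixed, $C$ does not depend on $\theta$, while $C_\theta$ may.

1. *Proof of (i).* Let $K_1=\overline B_{1/2}\times[-\frac12,-\frac14]$. By (F2), $\|Z\|_{L^{p_0}(K_1)}\le Ce$. Thus $\|q\|_{L^{p_0}(K_1)}\le C(1+e)$. All quasi-norms on a finite dimensional space are equivalent, so $\|q\|_1\le C(1+e)$.

For a unit vector $\xi$, the same bound on $Z$ provides a point $(x,t)\in B_{1/4}\times(-\frac12,-\frac14)$ with $Z(x\pm\xi/4,t)\le Ce$. At this point, since $Z\ge0$,

$$
A\xi\cdot\xi=\Delta^\xi_{1/4}u-\Delta_{1/4}^\xi Z\ge-\varepsilon-Ce .
$$

2. *Proof of (ii).* The function $g=h-q$ satisfies $0\le g\le Z$ and solves

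$$
G(D^2g)=g_t\quad\text{in } Q_{1/2},\qquad G(X)=F(A+X)-F(A).
$$

Let $s>0$. On the parabolic boundary of $B_{1/2}\times(-\frac14,\frac14-s)$ we have

$$
g(x,t+s)\le Z(x,t+s)\le Z(x,t)=g(x,t).
$$

By comparison, $g$ is nonincreasing in $t$. Since $\inf_{Q_{1/4}}g\le e$, there is a point of $\overline B_{1/4}\times\{\frac1{16}\}$ where $g\le e$. By (F2), $g\le Ce$ on $B_{1/4}\times\{-\frac1{16}\}$. By monotonicity in $t$, the same bound holds in $Q_{1/4}$.

3. Let

$$
\hat q=\tfrac12\hat Ax\cdot x+\hat b\cdot x+\hat l+\hat T t
$$

be the parabolic Taylor polynomial of $h$ at the origin. Then $F(\hat A)=\hat T$. Also $\hat T\le T$, because $g_t\le0$. By (ii) and (F3),

$$
\|\hat q-q\|_1\le Ce,\qquad |h-\hat q|\le Ce\,\theta^{2+\beta}\ \text{ in } Q_\theta . \tag{3.2}
$$

*Claim:*

$$
0\le T-\hat T\le C\theta^\beta e+C_\theta(m+d). \tag{3.3}
$$

By (2.2), there is $x_1$ with $|x_1|=\theta/2$ and $w(x_1,0)\ge c\theta^2$. We have $|Dw(\cdot,0)|\le C\theta$ in $B_\theta$ and $|w_t|\le M$. So there is a universal $c_1\le1/4$ such that $w>0$ on the closure of

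$$
D=B_{c_1\theta}(x_1)\times(-c_1^2\theta^2,0).
$$

We require $\theta\le c_1/4$, and put $t_1=-\frac34c_1^2\theta^2$ and $t_2=-\frac12c_1^2\theta^2$.

Let $Y\ge0$ be a supersolution in $Q_{1/2}$ that is of class $\mathcal S$ in $D$. The cylinder

$$
\overline B_{c_1\theta/2}(x_1)\times\big[-\tfrac13c_1^2\theta^2,-\tfrac14c_1^2\theta^2\big]
$$

is later than $t_2$ and earlier than $Q_{\theta^2}$. Applying the two inequalities of (F2) in turn, through this cylinder, we obtain

$$
Y(x_1,t)\le C_\theta\inf_{Q_{\theta^2}}Y\qquad\text{for } t_1\le t\le t_2 . \tag{3.4}
$$

We use (3.4) twice. Taking $Y=v$ gives $v(x_1,t_2)\le C_\theta m$.

Next take $Y=T+\Delta^0_\tau u$, with $\tau$ small. Then $0\le Y\le T$, and $Y=T$ on $\Lambda$. By (2.3), $Y$ is a supersolution in $Q_{1/2}$. It is of class $\mathcal S$ in $D$, where both $u$ and its translate solve $\mathcal F=0$. The essential infimum of $T-u_t$ over $Q_{\theta^2}$ equals $d$. So, letting $\tau\to0$,

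$$
T-u_t(x_1,t)\le C_\theta d\qquad\text{for } t_1\le t\le t_2 .
$$

Since $h=u-v$ and $v\ge0$, these two estimates give

$$
h(x_1,t_2)-h(x_1,t_1)\ge(T-C_\theta d)(t_2-t_1)-C_\theta m .
$$

By (3.2), the left side is at most $\hat T(t_2-t_1)+Ce\,\theta^{2+\beta}$. Dividing by $t_2-t_1=c_1^2\theta^2/4$ proves the claim.

4. *Proof of (iii).* We have $0\le T-T(\theta)\le d$. By (3.3),

$$
|T(\theta)-\hat T|\le\eta,\qquad\text{where }\ \eta=C\theta^\beta e+C_\theta(m+d).
$$

We may take the constant $C$ in $\eta$ to be at least the one in (3.2). Choose $s$ with $F(\hat A+sI)=T(\theta)$. By ellipticity, $|s|\le C\eta$. Set

$$
q'=\hat q+\tfrac s2|x|^2+(T(\theta)-\hat T)\,t-C'\theta^2\eta .
$$

If $C'$ is a large universal constant, then (3.2) gives

$$
0\le h-q'\le2C'\theta^2\eta\quad\text{in } Q_\theta .
$$

Since $h\le u$, the polynomial $q'$ is admissible at scale $\theta$. Since $Q_{\theta^2}\subset Q_{\theta/4}$, its error satisfies

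$$
e'\le\theta^{-2}m+2C'\eta\le C\theta^\beta e+C_\theta(m+d).
$$

Now fix $\theta$ so small that $C\theta^\beta\le1/2$. The bound on $\|q'-q\|_1$ follows from (3.2) and the definition of $q'$. ∎

**Proof of Theorem 1.3.** Let $r_k=\theta^k$, and write $\varepsilon_k,T_k,m_k,d_k$ for the values of $\varepsilon,T,m,d$ at $r_k$.

Choose $s$ with $F(sI)=T_0$; then $|s|\le C$. For large $C$, the polynomial $q_0=\frac s2|x|^2+T_0t-C$ is admissible at scale $1$, with error $e_0\le C$. Lemma 3.2 now produces polynomials

$$
q_k=\tfrac12A_kx\cdot x+b_k\cdot x+l_k+T_kt,
$$

admissible at scale $r_k$, with errors $e_k$. For $k\ge0$ put

$$
a_k=m_k+d_k+2^{-k},\qquad \tilde a_k=\sum_{i\ge0}2^{-|i-k|}a_i .
$$

By (3.1), the sequence $(a_k)$ is bounded by a universal constant. Note also that $\tilde a_j\le2^{|j-k|}\tilde a_k$. We proceed through four claims.

*Claim 1.*

$$
e_k+|A_{k+1}-A_k|+\frac{|b_k|}{r_k}+\frac{|l_k|}{r_k^2}\le C\tilde a_k .
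$$

Iterating Lemma 3.2(iii) gives $e_k\le C\tilde a_k$, and then $\|q_{k+1}-q_k\|_{r_k}\le C\tilde a_k$. By Lemma 3.2(i), $\|q_k\|_{r_k}\le C$, so $b_k\to0$ and $l_k\to0$. Therefore

$$
\frac{|b_k|}{r_k}+\frac{|l_k|}{r_k^2}\le C\sum_{j\ge k}\theta^{j-k}\tilde a_j\le C\tilde a_k\sum_{j\ge k}(2\theta)^{j-k}\le C\tilde a_k .
$$

*Claim 2.*

$$
m_k\le\tfrac1{14}\tilde a_k+C\big(\varepsilon_k^\sigma-\varepsilon_{k+2}^\sigma\big).
$$

We have $h_{r_k}\ge q_k$ in $Q_{r_k/2}$. By Lemma 3.2(i) and Claim 1,

$$
\varphi-h_{r_k}\le\varphi-q_k\le C(\varepsilon_k+\tilde a_k)\,r_k^2\quad\text{in } Q_{r_k/2}.
$$

Lemma 3.1 then gives

$$
\varepsilon_k-\varepsilon_{k+2}\ge c\,\frac{\varepsilon_km_k}{\varepsilon_k+\tilde a_k}.
$$

If $m_k\le\tilde a_k/14$, there is nothing to prove. Otherwise the right side is at least $c\min\{\varepsilon_k,m_k\}$. By the concavity of $s\mapsto s^\sigma$,

$$
\varepsilon_k^\sigma-\varepsilon_{k+2}^\sigma\ge\sigma\varepsilon_k^{\sigma-1}(\varepsilon_k-\varepsilon_{k+2})\ge c\min\{\varepsilon_k^\sigma,\ \varepsilon_k^{\sigma-1}m_k\}\ge c\,m_k .
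$$

The last step uses $m_k\le C\varepsilon_k^\sigma$, which follows from (3.1), and $\varepsilon_k\le2M$.

*Claim 3.* With $\gamma=\sigma/\kappa$,

$$
\sum_{k\ge N}\tilde a_k\le CN^{-\gamma}\qquad\text{for all } N\ge1 .
$$

By Claim 2, $a_k\le\frac1{14}\tilde a_k+z_k$, where

$$
z_k=C\big(\varepsilon_k^\sigma-\varepsilon_{k+2}^\sigma\big)+(T_k-T_{k+2})+2^{-k}\ge0 .
$$

The first two terms telescope. Since $T_k\le\varepsilon_k\le C\varepsilon_k^\sigma$, Lemma 2.4 gives

$$
\sum_{k\ge N}z_k\le C(1+N)^{-\gamma}\qquad\text{for all } N\ge0 . \tag{3.5}
$$

For a bounded sequence $y\ge0$, let

$$
y_k^*=\sum_{i\ge0}(2/3)^{|i-k|}y_i<\infty .
$$

We have $(2/3)^{|i-k|}\le(2/3)^{|j-k|}(3/2)^{|i-j|}$ and $\sum_{i\in\mathbb Z}(3/4)^{|i|}=7$. Hence $(\tilde a)^*_k\le7a_k^*$. It follows that $a_k^*\le\frac12a_k^*+z_k^*$, and so

$$
\tilde a_k\le a_k^*\le2z_k^* .
$$

Summing over $k\ge N$ and using (3.5),

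$$
\sum_{k\ge N}\tilde a_k\le C\sum_{i\ge N/2}z_i+C(2/3)^{N/2}\sum_{i\ge0}z_i\le CN^{-\gamma}.
$$

*Claim 4.* The matrices $A_k$ converge to a matrix $A\ge0$ with $F(A)=0$, and (1.3) holds.

By Claims 1 and 3, the limit $A$ exists, and for $k\geq1$,

$$
|A_k-A|+e_k+\frac{|b_k|}{r_k}+\frac{|l_k|}{r_k^2}\le Ck^{-\gamma}.
$$

Since $F(A_k)=T_k\to0$, we have $F(A)=0$. Lemma 3.2(i) gives $A\ge0$. By (3.1) and Lemma 3.2(ii),

$$
0\le u-q_k=v_{r_k}+(h_{r_k}-q_k)\le Cr_k^2(\varepsilon_k^\sigma+e_k)\quad\text{in } Q_{r_k/4}.
$$

In this cylinder we also have $|\varphi|+T_k|t|\le C\varepsilon_kr_k^2$. Using Lemma 2.4 once more, we conclude that

$$
\big|w-\tfrac12Ax\cdot x\big|\le Cr_k^2k^{-\gamma}\quad\text{in } Q_{r_k/4}.
$$

Undoing Normalization 2.1 gives (1.3) for all $r$ below a universal constant. For the remaining $r$, (1.3) follows from (1.2) and the bound $|A|\le C$. ∎

### 3.2. Structure of the singular set

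We return to the original variables and write $\omega(r)=|\log r|^{-\gamma}$.

**Proof of Theorem 1.4.** 1. Let $(x_0,t_0)$ and $(x_1,t_1)$ belong to $\Sigma\cap Q_{1/2}$, with $t_1\le t_0$. Let $0<r\le1/8$ satisfy $|x_0-x_1|\le r$. Denote by $A_0,A_1$ the matrices given by Theorem 1.3 at these two points, and put

$$
p_i(x)=\tfrac12A_i(x-x_i)\cdot(x-x_i),\qquad R=p_0-p_1 .
$$

Since $w(\cdot,t_1)\le w(\cdot,t_0)$, estimate (1.3) gives

$$
R\ge-Cr^2\omega(r)\ \text{ in } \overline B_r(x_0),\qquad R(x_0)=-p_1(x_0)\le0 . \tag{3.6}
$$

Taking second differences of $R$ at $x_0$, we find $A_0-A_1\ge-C\omega(r)I$. On the other hand, $F(D^2\varphi(x_i)+A_i)=0$ for $i=0,1$, so

$$
\mathcal M^-(A_0-A_1)\le F(D^2\varphi(x_0)+A_0)-F(D^2\varphi(x_0)+A_1)\le Cr^\alpha .
$$

These two inequalities give $|A_0-A_1|\le C\omega(r)$. Returning to (3.6), we obtain

$$
|D^jR|\le Cr^{2-j}\omega(r)\quad\text{in } \overline B_r(x_0),\qquad j=0,1,2 . \tag{3.7}
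$$

If $x_0=x_1$, we let $r\to0$ and get $A_0=A_1$. Thus $A=A(x_0)$ depends only on $x_0$, and it has the stated modulus of continuity.

2. Let $E=\pi(\Sigma\cap Q_{1/2})$. With $r=|x_0-x_1|$, the estimates (3.7) are the compatibility conditions of Whitney's extension theorem, in its form with a modulus of continuity [10]. So there is $f\in C^2(\mathbb R^n)$, whose Hessian has modulus of continuity $C\omega$, such that

$$
f=0,\qquad Df=0,\qquad D^2f=A\qquad\text{on } E .
$$

Let $x_0\in E$ with $\dim\ker A(x_0)=d$. Choose coordinates in which $\ker A(x_0)$ is spanned by the last $d$ basis vectors. Then the map $(\partial_1f,\dots,\partial_{n-d}f)$ has full rank at $x_0$ and vanishes on $E$. By the implicit function theorem, its zero set near $x_0$ is a $d$-dimensional manifold of class $C^{1,\omega}$. This manifold contains $E$ near $x_0$. ∎

## References

[1] A. Audrito, T. Kukuljan, Regularity theory for fully nonlinear parabolic obstacle problems, J. Funct. Anal. 285 (2023).

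[2] A. Blanchet, On the singular set of the parabolic obstacle problem, J. Differential Equations 231 (2006).

[3] L. P. Bonorino, Regularity of the free boundary for some elliptic and parabolic problems I, II, Comm. Partial Differential Equations 26 (2001).

[4] L. A. Caffarelli, The regularity of free boundaries in higher dimensions, Acta Math. 139 (1977).

[5] L. A. Caffarelli, The obstacle problem revisited, J. Fourier Anal. Appl. 4 (1998).

[6] M. Colombo, L. Spolaor, B. Velichkov, A logarithmic epiperimetric inequality for the obstacle problem, Geom. Funct. Anal. 28 (2018).

[7] A. Figalli, X. Ros-Oton, J. Serra, The singular set in the Stefan problem, J. Amer. Math. Soc. 37 (2024).

[8] A. Figalli, J. Serra, On the fine structure of the free boundary for the classical obstacle problem, Invent. Math. 215 (2019).

[9] A. Figalli, H. Shahgholian, A general class of free boundary problems for fully nonlinear parabolic equations, Ann. Mat. Pura Appl. 194 (2015).

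[10] G. Glaeser, Étude de quelques algèbres tayloriennes, J. Analyse Math. 6 (1958).

[11] C. Imbert, L. Silvestre, An introduction to fully nonlinear parabolic equations, in: An Introduction to the Kähler–Ricci Flow, Lecture Notes in Math. 2086, Springer, 2013.

[12] K.-A. Lee, Obstacle problems for the fully nonlinear elliptic operators, Ph.D. thesis, New York University, 1998.

[13] D. Li, L. Wang, Boundary differentiability of solutions of elliptic equations on convex domains, Manuscripta Math. 121 (2006).

[14] D. Li, K. Zhang, An optimal geometric condition on domains for boundary differentiability of solutions of elliptic equations, J. Differential Equations 254 (2013).

[15] E. Lindgren, R. Monneau, Pointwise regularity of the free boundary for the parabolic obstacle problem, Calc. Var. Partial Differential Equations 54 (2015).

[16] R. Monneau, On the number of singularities for the obstacle problem in two dimensions, J. Geom. Anal. 13 (2003).

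[17] A. Petrosyan, H. Shahgholian, Parabolic obstacle problems applied to finance, Contemp. Math. 439 (2007).

[18] O. Savin, H. Yu, Regularity of the singular set in the fully nonlinear obstacle problem, J. Eur. Math. Soc. 25 (2023).

[19] O. Savin, H. Yu, On the fine regularity of the singular set in the nonlinear obstacle problem, Nonlinear Anal. 218 (2022).

[20] K. Tso, On an Aleksandrov–Bakel'man type maximum principle for second-order parabolic equations, Comm. Partial Differential Equations 10 (1985).

[21] L. Wang, On the regularity theory of fully nonlinear parabolic equations I, II, Comm. Pure Appl. Math. 45 (1992).

[22] G. S. Weiss, A homogeneity improvement approach to the obstacle problem, Invent. Math. 138 (1999).
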